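# Sorting with stacks in series requires (1 − o(1)) log₂ n stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Knuth asked how many stacks in series are needed to sort every permutation of length $n$. The best known bounds were $0.561\log_2 n-O(1)$ and $\log_2 n+O(1)$. We prove that the answer is $(1+o(1))\log_2 n$, even for a random permutation. More generally, we determine the leading constant of the sorting time for every permutation class that omits a separable permutation and contains a monotone juxtaposition. We also prove that sorting with $d\ge3$ mutually connected stacks takes $(1+o(1))\,n\log_{d-1}n$ moves.

## 1. Introduction

Throughout, $\log=\log_2$, and

$$\varphi(k)=k^{2/3}(\log k)^{1/3},\qquad \Delta(n)=\varphi(\log n)=o(\log n).$$

### The problem and previous results

A permutation of length $n$ is fed into a row of $k$ stacks. A move transfers one element from the input to the first stack, from one stack to the next, or from the last stack to the output. Let $K(n)$ be the least $k$ for which every permutation of length $n$ can be sorted.

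Knuth [10, Exercises 5.2.4-19 and 20] showed that

$$\tfrac12\log n-O(1)\le K(n)\le\lceil\log n\rceil$$

and asked for the true rate of growth. Tarjan [15] improved the upper bound by an additive constant. The enumeration of Albert, Atkinson and Linton [1] raises the constant in the lower bound to $0.534$. The best lower bound I know of is Schaeffer's computer-assisted $0.561\log n-O(1)$ [14]. Jiang, Li and Vitányi [8] studied the average case, where the same gap arises. The problem appears in Vatter's 2026 collection of open problems [16].

### New results

**Theorem 1.** We have $K(n)=\log n-O(\Delta(n))$. The lower bound holds for all but a $2^{-n}$ fraction of the permutations of length $n$. Moreover, $k\ge2$ stacks in series sort at most $2^{(k+O(\varphi(k)))n}$ permutations of length $n$.

This follows from a theorem about permutation *classes*, that is, sets of permutations closed under taking patterns. Following Jelínek, Opler and Pekárek [7], let $\operatorname{wst}(\mathcal C;n)$ be the least $k$ such that every permutation of length $n$ is a product of at most $k$ members of $\mathcal C$.

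A permutation is *separable* if it can be built from the permutation $1$ by direct sums $\oplus$ and skew sums $\ominus$. Call a class *tame* if it is infinite and omits some separable permutation.

For $\varepsilon\in\{+,-\}^r$, let $\mathcal M_\varepsilon$ consist of the concatenations of $r$ possibly empty monotone runs whose directions are given by $\varepsilon$. The *arity* of a tame class $\mathcal C$ is the largest $r$ such that $\mathcal M_\varepsilon\subseteq\mathcal C$ or $\mathcal M_\varepsilon^{-1}\subseteq\mathcal C$ for some $\varepsilon\in\{+,-\}^r$. The arity is at least $1$, and it is less than the length of any omitted permutation.

**Theorem 2.** If $\mathcal C$ is tame with arity $r\ge2$, then

$$\log_r n-O_{\mathcal C}(\Delta(n))\le \operatorname{wst}(\mathcal C;n)\le\lceil\log_r n\rceil .$$

The lower bound holds for all but a $2^{-n}$ fraction of the permutations.

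The next result concerns Tarjan's networks [15], in which devices sit at the nodes of a directed acyclic graph and elements move along its edges.

**Theorem 3.** Let $f$ be the largest $n$ such that some acyclic network of $k_s$ stacks, $k_q$ queues and $k_d$ deques sorts every permutation of length $n$. If $k=k_s+k_q+k_d\ge2$, then

$$2^{k_s+k_q}3^{k_d}\le f\le 2^{k_s+k_q}3^{k_d}\,2^{O(\varphi(k))}.$$

Finally, consider the complete network of $d$ stacks, studied by Felsner and Pergel [4] and by König and Lübbecke [11]. A move takes the next input element or the top of a stack, and puts it on another stack or on the output. For fixed $d\ge3$, the worst-case number of moves is $\Theta(n\log n)$ [4]. Merging uses $n\log_{d-1}n+O(n)$ moves, whereas counting move sequences gives a lower bound of only about half as many.

**Theorem 4.** For fixed $d\ge3$, sorting with a complete network of $d$ stacks takes $n\log_{d-1}n+O_d(n\Delta(n))$ moves. This holds in the worst case and for almost all permutations.

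The sorting procedures in all four theorems are classical merging. The matching impossibility bounds are new.

### Method and credit

We use the framework of Jelínek, Opler and Pekárek, and one part of our proof resembles their lower-bound idea [7, Section 6]. They draw a sorting procedure as a diagram of strands. They then use the hereditary restriction to cut each step into a few nearly monotone bundles, each of which can be routed as a whole.

Their argument applies to classes that contain neither a monotone juxtaposition nor all layered permutations. It therefore does not apply to a stack, and they do not consider leading constants. Their question about layered permutations was recently answered by Kozma [12] by a different method.

We form bundles at a scale chosen by the pigeonhole principle, and we use a counting argument where they use a tree-width estimate. For stacks, the proof has three parts.

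1. At a suitable scale, a stack essentially splits its input in two, rearranges a few long monotone ribbons, and merges two sequences.
2. In a batch of $s$ stacks, all splits can be moved to the front and all merges to the back. What remains in the middle has a short description.
3. The $2^s$-way merge ending one batch and the $2^s$-way split starting the next can be described together by $s+4$ bits per element, instead of $2s$.

## 2. Notation

Let $P,Q$ be linear orders on an $n$-element set $X$. Write $[P,Q]$ for the permutation that sends the $P$-rank of each element to its $Q$-rank. If $P$ is the input order and $Q$ is the sorted order, then $[P,Q]$ is the permutation being sorted. Restricting both orders to a subset gives a pattern of $[P,Q]$.

A *diagram* is a sequence of orders $P_0,\dots,P_k$ on $X$. Its $i$-th *step* is $[P_{i-1},P_i]$. The product of its steps is $[P_0,P_k]$.

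For a labelling $a$ of $X$, let $P^a$ be the stable sort of $P$ by $a$: elements are compared by label, and ties are broken by $P$. Labels that are tuples are compared lexicographically. If $a$ takes values in $[q]=\{1,\dots,q\}$, then $[P,P^a]$ is determined by the word of labels along $P$, so it has at most $q^n$ possible values.

A *ribbon* of $(P,Q)$ is a set that is an interval in both orders and on which the two orders are equal or opposite. Let $\rho([P,Q])$ be the least number of ribbons that partition $X$. Two facts will be used.

- Deleting elements does not increase $\rho$.
- Inserting one element increases $\rho$ by at most $3$. It makes at most one cut in each order and forms a ribbon by itself.

A class is *$c$-small* if it has at most $c^m$ members of each length $m$, and *small* if this holds for some $c$. The closure of a $c$-small class under $\oplus$ is a $2c$-small class.

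We use the Erdős–Szekeres theorem and the following two results.

**Knuth [9, Section 2.2.1].** One stack sorts exactly the class $\operatorname{Av}(231)$ of permutations avoiding $231$. This class is $4$-small.

**Marcus–Tardos [13].** For every permutation $\tau$ there is a constant $c$ such that $\operatorname{Av}(\tau)$ is $c$-small, and every $g\times g$ zero-one matrix avoiding the permutation matrix of $\tau$ has at most $cg$ ones.

## 3. Counting diagrams with few ribbons

### A merge followed by a split

**Lemma 5.** Let $1\le R\le n$. At most $(16R)^n$ permutations of length $n$ have the form $[P^u,P^v]$ with $u,v:X\to[R]$.

These permutations form a geometric grid class. That its growth rate is $O(R)$ also follows from Bevan's theorem [3] and the Heilmann–Lieb bound [6]. We need a bound that is uniform in $R$ and $n$, so we give a direct encoding in the spirit of Godsil's tree-like walks [5].

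*Proof.* Form a bipartite multigraph with $R$ left and $R$ right vertices. Each $x\in X$ is an edge between left vertex $u(x)$ and right vertex $v(x)$. For a vertex $w$ that has a remaining edge, define the procedure Remove$(w)$ as follows.

1. Let $x$ be the $P$-first remaining edge at $w$, and let $w'$ be its other end. Write an opening parenthesis and the number of $w'$.
2. While $x$ is not the $P$-first remaining edge at $w'$, call Remove$(w')$.
3. Delete $x$ and write a closing parenthesis.

By induction on the $P$-rank of $x$, the call terminates and deletes only $x$ and edges preceding $x$. Every edge is deleted at a moment when it is first at both of its ends.

For each left vertex $w=1,\dots,R$ in turn, call Remove$(w)$ until no edge remains at $w$. Let $n_w$ be the number of edges deleted during this stage. The full transcript is a balanced word of $n$ pairs of parentheses, each carrying a number from $[R]$.

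The transcript and the numbers $n_w$ determine the starting vertex of every call, because a nested call starts at the vertex $w'$ of its parent. Hence they determine the sequence of pairs $(u(x),v(x))$ in the order of deletion. On the edges at any one vertex, this order agrees with $P$. The sequence therefore determines $[P^u,P^v]$.

The number of encodings is at most $4^nR^n\binom{n+R-1}{R-1}\le(16R)^n$. ∎

### Bundlings

Fix an integer $r\ge2$. For $k\ge2$, put

$$s=\big\lceil (k/\log k)^{1/3}\big\rceil,\qquad L=\big\lceil (k\log^2k)^{1/3}\big\rceil,\qquad R=r^{s+1}.$$

Then $L=O(k)$, and

$$\frac ks+\frac kL\log k+L\log(kR)=O(\varphi(k)).\tag{1}$$

**Definition.** A *$p$-bundling* of $(P,Q)$ consists of

- labellings $a,b:X\to[p]$,
- a set $E\subseteq X$ of *exceptional* elements, and
- a partition of $X\setminus E$ into $N$ ribbons of the orders $P^a,Q^b$ restricted to $X\setminus E$.

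Its *cost* is $|E|+RN$.

**Proposition 6.** Fix $r\ge2$, a constant $A$ and a small class $\mathcal D$. Let $k\ge2$ and $r_1,\dots,r_k\in[r]$. Call $[P,Q]$ *good* if there are a colouring $\chi$ of $X$ with at most $2^{A\varphi(k)}$ colours and a diagram $P_0,\dots,P_k$ such that

- $P_0=P^\chi$, $P_k=Q^\chi$, and every step lies in $\mathcal D$;
- each step $i$ has an $r_i$-bundling, and these bundlings have total cost at most $Akn/L$.

Then the number of good permutations of length $n$ is at most

$$\big(r_1\cdots r_k\;2^{O(\varphi(k))}\big)^n,\tag{2}$$

where the implied constant depends only on $r$, $A$ and $\mathcal D$.

Since $n!\le n^n$, a bound of the form (2) is trivial when $\log n=O(\varphi(k))$. We use this observation, here and later, to assume that $n$ is large.

*Proof.* Assume $n\ge(kR)^2$. The permutations $[P,P^\chi]$ and $[Q^\chi,Q]$ together have at most $2^{2A\varphi(k)n}$ possible values. So it suffices to count the products $[P_0,P_k]$. Let $a_i,b_i,E_i,N_i$ describe the bundling of step $i$.

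**Step 1: permutations with few ribbons.** Suppose $\mathcal D$ is $c$-small. The permutations $[U^a,V^b]$, where $[U,V]\in\mathcal D$ and $a,b$ take values in $[r]$, form an $r^2c$-small class. Let $\mathcal D'$ be its closure under $\oplus$. This is $c'$-small with $c'=2r^2c$.

A permutation in $\mathcal D'$ with $m$ ribbons is determined by the ribbon lengths, their directions, and the pattern formed by one element from each ribbon. That pattern lies in $\mathcal D'$. Therefore

$$\sum_{\tau\in\mathcal D',\,|\tau|=n}k^{-\rho(\tau)}\le\sum_m\binom nm\Big(\frac{2c'}k\Big)^m\le e^{2c'n/k}.$$

Taking the $k$-th power, the number of tuples $(\tau_1,\dots,\tau_k)$ of length-$n$ members of $\mathcal D'$ with $\sum_i\rho(\tau_i)\le B$ is at most

$$k^Be^{2c'n}.\tag{3}$$

**Step 2: one batch.** Divide the steps greedily into maximal consecutive *batches* in which the product of the $r_i$ is at most $R$. This division depends only on $r_1,\dots,r_k$.

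Consider one batch, and renumber its steps as $1,\dots,t$. For $0\le i\le t$, define

$$\lambda_i=(b_1,\dots,b_i,a_{i+1},\dots,a_t),\qquad Q_i=P_i^{\lambda_i}.$$

Each $\lambda_i$ takes values in $[r_1]\times\dots\times[r_t]$, a set of size at most $R$. For $1\le i\le t$, define

$$\mu_i=(b_1,\dots,b_{i-1},a_{i+1},\dots,a_t),\qquad \tau_i=\big[(P_{i-1}^{a_i})^{\mu_i},\,(P_i^{b_i})^{\mu_i}\big].$$

The permutation $\tau_i$ is the direct sum of the patterns of $[P_{i-1}^{a_i},P_i^{b_i}]$ on the fibres of $\mu_i$. There are at most $R$ fibres. The pattern on a fibre $Z$ can be partitioned into at most $N_i+3|E_i\cap Z|$ ribbons. Hence

$$\tau_i\in\mathcal D',\qquad \rho(\tau_i)\le RN_i+3|E_i|.\tag{4}$$

Both $Q_{i-1}$ and $(P_{i-1}^{a_i})^{\mu_i}$ list the fibres of $\lambda_{i-1}$ one after another, each in the order $P_{i-1}$. They differ only by a fixed reordering of the fibres. So the permutation between them is determined by the fibre sizes. The same holds for $(P_i^{b_i})^{\mu_i}$ and $Q_i$.

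Thus the *interior* $[Q_0,Q_t]$ of the batch is determined by $\tau_1,\dots,\tau_t$ and at most $2tR$ integers from $\{0,\dots,n\}$.

Now apply (3) and (4) to all $k$ steps, with $B=3Akn/L$. The number of choices for the interiors of all batches together is at most

$$(n+1)^{2kR}\,k^{3Akn/L}\,e^{2c'n}=2^{O(\varphi(k))n}.$$

Here we used (1) and $kR\le\sqrt n$.

**Step 3: joining the batches.** Let $m$ be the number of batches. The product $[P_0,P_k]$ is the composition of the interiors with the following permutations.

- At the beginning there is a stable sort with at most $R$ labels, and at the end there is the inverse of such a sort. Together they have at most $R^{2n}=2^{O(\varphi(k))n}$ possible values.
- Between consecutive batches there is a permutation $[P_i^u,P_i^v]$. Here $P_i$ is their common order, $u$ is the last labelling $\lambda$ of the earlier batch, and $v$ is the first labelling $\lambda$ of the later one. By Lemma 5, each of these has at most $(16R)^n$ possible values.

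In every batch except the last, the product of the $r_i$ exceeds $R/r=r^s$. Hence $r^{s(m-1)}\le r_1\cdots r_k\le r^k$, and so $m-1\le k/s$. It follows that

$$(16R)^{m-1}=(16r)^{m-1}r^{s(m-1)}\le(16r)^{k/s}\,r_1\cdots r_k .$$

Multiplying the counts and using (1) gives (2). ∎

## 4. Finding ribbons in tame classes

**Lemma 7.** Let $\mathcal C$ be tame with arity $p$. There is a constant $T$ with the following property. If $[P,Q]\in\mathcal C$, there do not exist $p+1$ disjoint intervals of one order and $T$ disjoint intervals of the other such that each of the former meets each of the latter.

*Proof.* Suppose not. After replacing $\mathcal C$ by its inverse if necessary, there are such configurations with $p+1$ intervals of $P$ and arbitrarily many intervals of $Q$. Choose one element from each intersection.

Apply the Erdős–Szekeres theorem once for each $P$-interval. This leaves $T'$ of the $Q$-intervals, with $T'$ arbitrarily large, such that the remaining chosen elements in each $P$-interval are monotone. Let $\varepsilon\in\{+,-\}^{p+1}$ record their directions.

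Every $\pi\in\mathcal M_\varepsilon$ of length at most $T'$ is a pattern of this configuration. Indeed, if the value $y$ lies in the $i$-th run of $\pi$, represent it by the chosen element in the $i$-th $P$-interval and the $y$-th remaining $Q$-interval. Some $\varepsilon$ occurs with unbounded $T'$. Then $\mathcal M_\varepsilon\subseteq\mathcal C$, contradicting the definition of $p$. ∎

**Proposition 8.** Fix a finite family $\mathfrak F$ of tame classes. Let $k\ge2$, and let $\mathcal C_1,\dots,\mathcal C_k\in\mathfrak F$ have arities $r_1,\dots,r_k$. Then the number of length-$n$ permutations $\sigma_k\circ\dots\circ\sigma_1$ with $\sigma_i\in\mathcal C_i$ is at most

$$\big(r_1\cdots r_k\;2^{O_{\mathfrak F}(\varphi(k))}\big)^n.$$

*Proof.* Let $r\ge2$ bound all arities in $\mathfrak F$, and define $s,L,R$ as in Section 3. Choose $T$ from Lemma 7 and a Marcus–Tardos constant $c$, both valid for every class in $\mathfrak F$. Put

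$$W=Rk^{r+3}.$$

By (1), $L\log W=O(\varphi(k))$, so we may assume $n\ge W^L$.

Let $P_0,\dots,P_k$ be a diagram whose $i$-th step lies in $\mathcal C_i$. We show that $[P_0,P_k]$ is good in the sense of Proposition 6.

**Step 1: choosing a scale.** Define

$$\mathcal T_0=\{1\},\qquad \mathcal T_{p+1}=\{\alpha\oplus\beta,\ \alpha\ominus\beta:\ \alpha,\beta\in\mathcal T_p\}.$$

Every separable permutation is a pattern of a member of $\mathcal T_p$ for all large $p$. In a given step, define the *depth* of a nonempty set $Y\subseteq X$ as the largest $p$ such that all members of $\mathcal T_p$ occur as patterns in $Y$. Depth is monotone under inclusion. By tameness, it is at most a constant $h=h(\mathfrak F)$.

For $0\le j\le L$, cut each order into consecutive *$j$-blocks* of $W^j$ elements, the last of which may be shorter. A *$j$-cell* of step $i$ is a nonempty intersection of a $j$-block of $P_{i-1}$ with a $j$-block of $P_i$. Each $j$-cell lies in a $(j+1)$-cell.

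Call $x$ *$j$-unstable in step $i$* if its $j$-cell has smaller depth than its $(j+1)$-cell. For each pair $(x,i)$, this happens for at most $h$ values of $j$. So we can fix $j\in\{0,\dots,L-1\}$ for which at most $hkn/L$ pairs $(x,i)$ are unstable.

From now on, $j$-blocks and $j$-cells are called *fine*, and $(j+1)$-blocks and $(j+1)$-cells are called *coarse*. Each order has $g\le2n/W^{j+1}$ coarse blocks.

**Step 2: colouring.** Greedily choose a colouring $\chi$ with $q=(k+1)W^j$ colours so that elements sharing a fine block in any of the $k+1$ orders have different colours. Then $\log q=O(\varphi(k))$.

We will use the diagram $P_0^\chi,\dots,P_k^\chi$. Its steps lie in the closure of $\bigcup\mathfrak F$ under $\oplus$, which is a small class.

*Claim. In any step, the stable elements of one colour in one coarse cell $Y$ form a monotone sequence.*

Let $p$ be the depth of $Y$. Two such elements lie in different fine blocks of both orders. Their fine cells lie in $Y$ and have depth $p$. If the two elements form an increasing pair, then $Y$ contains $\alpha\oplus\beta$ for all $\alpha,\beta\in\mathcal T_p$. If they form a decreasing pair, then $Y$ contains every $\alpha\ominus\beta$. If pairs of both kinds existed, $Y$ would have depth at least $p+1$. This proves the claim.

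**Step 3: exceptional elements.** Fix a step $i$. By the Marcus–Tardos theorem, it has at most $cg$ coarse cells. Call a coarse block of $P_{i-1}$ or $P_i$ *heavy* if it contains more than $k$ of these cells. Each of the two orders has at most $cg/k$ heavy blocks, so at most $4cn/k$ elements lie in heavy blocks.

Let $E_i$ consist of those elements and the elements that are unstable in step $i$. Then

$$\sum_i|E_i|\le 4cn+hkn/L=O(kn/L).\tag{5}$$

**Step 4: labels.** Cut each non-heavy coarse block of $P_{i-1}$ greedily into *segments*, which are maximal intervals meeting at most $r_i$ coarse cells.

Suppose the block has $z$ segments. Extend each odd-numbered segment, unless it is the last segment, by the next element. This gives $\lfloor z/2\rfloor$ disjoint intervals, each meeting exactly $r_i+1$ cells. These cells lie in different coarse blocks of $P_i$. By Lemma 7, any one set of $r_i+1$ cells arises in this way at most $T-1$ times. There are at most $k^{r+1}$ such sets, so

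$$z\le2Tk^{r+1}.$$

Within each segment, give the cells it meets distinct numbers from $[r_i]$. Let $a(x)$ be the number of the cell of $x$ in the segment of $x$. In heavy blocks, put $a(x)=1$. Define the segments of $P_i$ and a labelling $b$ in the same way.

**Step 5: ribbons.** Fix a colour and a coarse cell $Y$. Let $Z$ be the set of non-exceptional elements of that colour in $Y$. By the claim, $Z$ is monotone. Cut it into pieces wherever two consecutive elements lie in different segments of either order.

Each piece is a ribbon of $(P_{i-1}^\chi)^a$ and $(P_i^\chi)^b$ restricted to $X\setminus E_i$. To see this, suppose a non-exceptional element $y$ lies between two elements of a piece in the first order. Then $y$ has their label and colour, and it lies between them in $P_{i-1}$. It is therefore in their segment. Having their label, it is also in their cell. Hence $y\in Z$, and $y$ belongs to the piece. The same argument applies to the second order.

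The number of pieces of $Z$ is at most the total number of segments, in both orders, that meet $Y$. Each segment meets at most $r$ cells. Summing over cells and colours, the number of ribbons is

$$N_i\le q\cdot r\cdot2g\cdot2Tk^{r+1}\le\frac{8rT(k+1)k^{r+1}n}{W}=O\Big(\frac n{kR}\Big).$$

We have constructed an $r_i$-bundling of each step. By (5) and the last bound, their total cost is $O(kn/L)$. Proposition 6 completes the proof. ∎

## 5. Proofs of Theorems 1–3

The matching construction is radix sort.

**Lemma 9.** Let $\varepsilon_i\in\{+,-\}^{r_i}$ for $i\in[k]$, and let $n\le r_1\cdots r_k$. Every permutation of length $n$ equals $\sigma_k\circ\dots\circ\sigma_1$ for some $\sigma_i\in\mathcal M_{\varepsilon_i}$.

*Proof.* Fix $P_k$, and give the elements distinct labels $(a_1,\dots,a_k)\in[r_1]\times\dots\times[r_k]$. For $i=k,\dots,1$, obtain $P_{i-1}$ from $P_i^{a_i}$ by reversing the fibres of $a_i$ whose sign in $\varepsilon_i$ is negative. Then $[P_{i-1},P_i]\in\mathcal M_{\varepsilon_i}$.

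The relative order of two elements in $P_0$ depends only on their labels. It is decided by the first coordinate where the labels differ and by the signs attached to the earlier coordinates. So the labels can be assigned to make $P_0$ any prescribed order. ∎

**Proof of Theorem 2.** The upper bound follows from Lemma 9, taking inverses if necessary.

The number of products of exactly $k$ length-$n$ members of $\mathcal C$ is nondecreasing in $k$. By Proposition 8 and $n!\ge(n/e)^n$, the fraction of permutations that are products of at most $k$ members is therefore at most

$$k\Big(\frac{e\,r^k\,2^{O(\varphi(k))}}n\Big)^n .$$

Take $k=\lfloor\log_rn-A\Delta(n)\rfloor$ with $A$ a sufficiently large constant. For large $n$ we have $2\le k\le\log n$, so $\varphi(k)\le\Delta(n)$. The fraction is then at most $k4^{-n}\le2^{-n}$. ∎

**Proof of Theorem 1.** The input order and the orders in which the elements leave the successive stacks form a diagram with steps in $\operatorname{Av}(231)$. The permutation $231=12\ominus1$ is separable, so this class is tame and has arity less than $3$. It contains $\mathcal M_{(-,+)}$, so its arity is $2$. The result now follows from Proposition 8, Theorem 2 and Knuth's upper bound. ∎

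**Proof of Theorem 3.** Number the devices $1,\dots,k$ in topological order. Let $P_i$ be the order in which elements leave the set consisting of the input and devices $1,\dots,i$. An element that does not visit device $i$ leaves the sets for $i-1$ and $i$ in the same move. So step $i$ can be sorted by device $i$ together with a *bypass*, an edge leading directly from its input to its output.

Conversely, every diagram with such steps can be realised in the network with all forward edges. Given a schedule for the first $i-1$ devices, redirect into device $i$ those output moves that do not bypass it. Then insert the moves out of device $i$ where its own schedule requires them.

By Proposition 8 and Lemma 9, it remains to show that the three classes are tame, have arities $2,2,3$, and contain classes $\mathcal M_\varepsilon$ with those numbers of runs.

*Stack.* A bypass adds nothing, since an element can be pushed and immediately popped. This case was treated above.

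*Queue with bypass.* Every sortable permutation is a union of two increasing sequences, so it avoids the separable permutation $321$. The class contains $\mathcal M_{(+,+)}$: store the first run and merge it with the second. Its arity is therefore $2$.

*Deque.* Again a bypass adds nothing. The class contains $\mathcal M_{(-,-,+)}$: store the first two runs at opposite ends and merge them with the third.

The class omits the separable permutation $52341=1\ominus123\ominus1$. Indeed, $5,2,3,4$ must all be stored before any output. For $2$ to be accessible, they must be arranged as $2,5,3,4$ or its reverse. Then $3$ is blocked.

Suppose the arity were at least $4$. Then the deque could sort an input consisting of four consecutive groups $G_1,\dots,G_4$, where the output consists of four consecutive rounds, each containing one element of every group. At all times, the arrival times of the elements in the deque, read from left to right, first decrease and then increase.

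After round 1, all of $G_1\cup G_2\cup G_3$ has arrived. In round 2, an element of $G_1$ leaves, say from the left end. At that moment, the remaining elements of $G_1$, $G_2$ and $G_3$ must appear in this order from left to right. The round-3 element of $G_2$ is then trapped between the round-4 elements of $G_1$ and $G_3$. So the arity is $3$. ∎

## 6. Complete networks: proof of Theorem 4

### Upper bound

We show by induction on $t$ that the next $(d-1)^t$ or fewer input elements can be placed on any chosen stack, sorted in either direction. This uses $t+1$ moves per element and does not disturb earlier contents.

The case $t=0$ is trivial. For the induction step, place $d-1$ groups on the other stacks, sorted in the opposite direction, and merge them. Including the output moves, the total is $n\log_{d-1}n+O(n)$.

### Lower bound

**Proposition 10.** For $k\ge2$, at most $\big((d-1)^k2^{O_d(\varphi(k))}\big)^n$ permutations of length $n$ can be sorted without moving any element more than $k$ times.

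*Proof.* We apply Proposition 6 with $r=r_1=\dots=r_k=d-1$. Put $W=Rk^4$. As before, we may assume $n\ge W^L$. Fix a sorting procedure that moves each element at most $k$ times.

**Step 1: choosing a scale.** Cut the sequence of moves into $j$-blocks of $W^j$ consecutive moves. A *stay* is a push together with its matching pop. For each stay there is at most one $j$ such that its two moves lie in different $j$-blocks but in the same $(j+1)$-block. Fix $j\in\{0,\dots,L-1\}$ for which there are at most $kn/L$ such stays, and call them *medium*.

Again, call the $j$-blocks fine and the $(j+1)$-blocks coarse. There are $g\le2kn/W^{j+1}$ coarse blocks. A stay is *long* if its two moves lie in different coarse blocks. We then also call its push and its pop long.

**Step 2: the diagram.** A *transit* of an element is the set of all its moves in one fine block, provided that this set is nonempty. Number the transits of $x$ chronologically as $0,\dots,\ell(x)$, where $\ell(x)<k$. By *stay $i$* of $x$ we mean the stay between its transits $i-1$ and $i$. This stay is medium or long.

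Each element shares a fine block with fewer than $kW^j$ others. So there is a colouring with $q=k^2W^j$ colours in which elements of the same colour have the same value of $\ell$ and never move in the same fine block. We have $\log q=O(\varphi(k))$.

For $0\le i\le k$, let $P_i$ order the elements first by colour and then by the time of transit $\min(i,\ell(x))$. Then $P_0$ and $P_k$ are the input and output orders, stably sorted by colour.

On a colour with $\ell<i$, step $i$ is the identity. On any other colour, $P_{i-1}$ and $P_i$ are the orders of the pushes and the pops of the stays numbered $i$. Partitioning by stack shows that every step is a union of $d$ subsequences that avoid $231$. Such permutations form a $4d^2$-small class.

**Step 3: phases.** Within a coarse block, all long pops from a given stack precede all long pushes onto it. Otherwise an element that remains beyond the end of the block would cover an older element that must leave during the block.

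Cut each coarse block just after the last long pop from each stack. This divides it into at most $d+1$ *phases*. In any one phase, no stack has both a long pop and a long push.

Call a transit *broken* if it is not contained in one phase. There are at most $dg$ cuts, each breaking at most $W^j$ transits. So at most $2dkn/W\le2dn$ transits are broken.

**Step 4: exceptional elements and labels.** In step $i$, call $x$ *active* if $i\le\ell(x)$. Put an active element $x$ into $E_i$ if any of the following holds:

- $i=1$ or $i=\ell(x)$;
- one of its stays $i-1,i,i+1$ is medium;
- one of its transits $i-1,i$ is broken.

Then $\sum_i|E_i|\le2n+3kn/L+4dn=O(kn/L)$.

Let $x$ be active and non-exceptional. Let $S$ be the stack hosting its stay $i$, and let $F$ and $F'$ be the phases containing its transits $i-1$ and $i$.

The phase $F$ contains the long pop that ends stay $i-1$. Hence at most $d-1$ stacks receive long pushes in $F$. Fix a numbering of these stacks that depends only on $F$, and let $a(x)\in[d-1]$ be the number of $S$.

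Similarly, $F'$ contains the long push that begins stay $i+1$. Hence at most $d-1$ stacks have long pops in $F'$. Fix a numbering of them that depends only on $F'$, and let $b(x)\in[d-1]$ be the number of $S$.

Give all other elements the labels $a=b=1$.

**Step 5: ribbons.** Each inactive colour class is one ribbon of $P_{i-1}^a$ and $P_i^b$. Group the active non-exceptional elements by their colour and their triple $(S,F,F')$. In each group, all pushes precede all pops, so the two orders are opposite on the group.

Suppose a non-exceptional element $y$ lies between two elements of a group in $P_{i-1}^a$. Then $y$ has their label and colour, and its push lies between theirs. It is therefore pushed onto $S$ during $F$. Its stay is long, so it is still in $S$ when the later of the two is pushed. Consequently it is popped between them, and it belongs to the group. The same argument with time reversed applies to $P_i^b$. So each group is a ribbon once $E_i$ is removed.

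For a fixed stack $S$, regard the pairs $(F,F')$ that occur as the edges of a graph on the phases. The stack discipline forbids two edges $(F_1,F_1')$ and $(F_2,F_2')$ with $F_1<F_2<F_1'<F_2'$. The graph is therefore outerplanar and has at most $2(d+1)g$ edges. Thus

$$N_i\le q\big(1+2d(d+1)g\big)=O(k^3n/W)=O\big(n/(kR)\big).$$

The total cost is $O(kn/L)$, and Proposition 6 applies. ∎

Now suppose that $\pi$ can be sorted with at most $kn$ moves in total. Then at least $m=\lceil n/(k+1)\rceil$ elements are moved at most $k$ times each. Keep $m$ of them and delete all moves of the other elements. The result is a valid sorting procedure for a pattern of $\pi$ of length $m$.

In a uniformly random permutation, the pattern on any fixed $m$ positions is uniformly random. By Proposition 10, the probability that $kn$ moves suffice is therefore at most

$$\binom nm\frac{\big((d-1)^k2^{O(\varphi(k))}\big)^m}{m!}\le\Big(\frac{e^2(k+1)^2(d-1)^k\,2^{O(\varphi(k))}}{n}\Big)^m .$$

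For $k=\lfloor\log_{d-1}n-A\Delta(n)\rfloor$, with $A$ a sufficiently large constant and $n$ large, this is at most $2^{-m}$. Theorem 4 follows. ∎

## 7. What remains open

Theorem 1 determines $K(n)$ asymptotically, but not its second-order term. I do not know whether $\log n-K(n)$ is unbounded, and I do not claim that the error term $\Delta(n)$ is optimal.
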